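\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pass}{\mathsf{pass}}
\newcommand{\done}{\mathsf{done}}
\newcommand{\ABA}{\textup{\textsc{Agree}}}
\newcommand{\Short}{\textup{\textsc{Shortlist}}}

\title{Almost-Surely Terminating Asynchronous Byzantine Agreement\\ with Optimal Resilience in Constant Expected Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
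\noindent
We study Byzantine agreement among $n$ asynchronous processes with private channels and no setup. An unbounded adversary controls the schedule and adaptively corrupts up to $t<n/3$ processes. At this resilience, the known constant-time protocols run forever with positive probability (Canetti and Rabin, STOC~1993). For protocols that terminate with probability~$1$, the best known bound on the expected time is $O(n)$ (Wang, 2015; Bangalore, Choudhury and Patra, JACM~2020).

We give a protocol that never errs, terminates with probability~$1$, and takes $O(1)$ expected time for every $t<n/3$. It sends $O(n^5\log n)$ bits in expectation and uses polynomial local computation. The same bounds hold for agreement on a core set. A known reduction then gives asynchronous quantum agreement against a full-information adversary in $O(1)$ expected time for $t<n/3$, which answers a question of Ben-Or and Hassidim (STOC~2005).

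The protocol never waits for a secret to be reconstructed. We show that an adversary who keeps the secrets closed must leave so many conflicts that every process can write down a constant number of guesses for the corrupted set, one of them nearly exact. A nearly exact guess yields a working coin, and a wrong guess blocks nobody.
\end{abstract}

\section{Introduction}

No deterministic protocol reaches agreement in an asynchronous system with one faulty process~\cite{FLP85}. The most one can ask of a randomized protocol is that it never errs, terminates with probability~$1$, takes constant expected time, and tolerates $t<n/3$ Byzantine processes, which is the largest possible number.

In a synchronous network these goals are compatible. Feldman and Micali~\cite{FM97} achieve them with private channels, and Ben-Or and Hassidim~\cite{BH05} achieve them with quantum channels against a full-information adversary. Olkowski~\cite{Olk26} recently reduced the quantum communication to $O(n\log^8n)$ qubits, at the price of $O(\log^4 n)$ rounds and resilience $(1/3-\varepsilon)n$. All three protocols open their coins at fixed deadlines, by which every correct share has arrived.

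Without deadlines, and without cryptographic assumptions, the four goals have not been met together with any amount of communication. Feldman~\cite{Fel88} needs $t<n/4$. The protocol of Canetti and Rabin~\cite{CR93} tolerates $t<n/3$ but fails to terminate with positive probability. Abraham, Dolev and Halpern~\cite{ADH08} obtained termination with probability~$1$ in $O(n^2)$ expected time. Wang~\cite{Wan15} and Bangalore, Choudhury and Patra~\cite{BCP20} improved this to $O(n)$, leaving the following question open.
\begin{quote}
\emph{Can asynchronous Byzantine agreement with $t<n/3$ terminate with probability~$1$ in constant expected time?}
\end{quote}
We show that it can, both with private classical channels and with quantum channels in the full-information model.

\subsection{Model and complexity measures}

The processes $P=[n]$ are connected by private authenticated channels and share no setup. The adversary is computationally unbounded. It schedules all deliveries and sees the endpoints, label and length of every message. It may corrupt up to $t<n/3$ processes, at moments of its choice. On corrupting a process it learns the entire past of that process, and it may alter or drop the undelivered messages that the process has sent. We write $C_T$ for the set corrupted by moment $T$, and $C$ for the set ever corrupted. A process is \emph{honest} until it is corrupted, and \emph{correct} if it lies outside $C$.

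Each process has an input bit. \emph{Agreement} means that no two correct processes decide differently. \emph{Validity} means that if all correct inputs are $x$, no correct process decides $1-x$. Time is measured in the standard way~\cite{CR93}: execution starts at time $0$, and one unit bounds the delay of every message between correct processes. Processes have no clocks. Communication is the number of bits sent by honest processes.

In the proofs we take $n=3t+1$ and $t\ge1$. If $n$ is larger, the first $3t+1$ processes run the protocol, and every other process adopts a decision announced by $t+1$ of them. The case $t=0$ is trivial.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that the following holds for all $n$ and $t<n/3$. Protocol \ABA{} satisfies agreement and validity in every execution. For every adversary and every $T$, all correct processes decide and halt by time $T$, except with probability at most $c\,2^{-T/c}$. In particular, the protocol terminates with probability~$1$ and its expected time is $O(1)$. Its expected communication is $O(n^5\log n)$ bits, and its expected local computation is polynomial in $n$.
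\end{theorem}

Ben-Or and Hassidim~\cite{BH05} gave a constant-time asynchronous quantum protocol for $t<n/4$ and asked about the range $n/4\le t<n/3$. Theorem~\ref{thm:main} settles the whole range.

\begin{corollary}\label{cor:quantum}
In the asynchronous quantum full-information model of~\cite{BH05,LSZ24}, Byzantine agreement against $t<n/3$ adaptive corruptions can be solved with probability~$1$, in $O(1)$ expected time and with $O(n^5)$ expected messages.
\end{corollary}

In \emph{agreement on a core set}, all correct processes output the same $n-t$ pairs $(j,x_j)$ with distinct $j$, where $x_j$ is the input of $j$ whenever $j$ is correct.

\begin{theorem}\label{thm:acs}
For $n=3t+1$ and inputs of at most $n^2$ bits, agreement on a core set can be solved without error, in $O(1)$ expected time and with $O(n^5\log n)$ expected bits.
\end{theorem}

Table~\ref{tab} lists the earlier bounds. Our constants are extremely large, so the results are asymptotic only. Corollary~\ref{cor:quantum} counts messages; it does not improve the synchronous qubit bound of~\cite{Olk26}.

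\begin{table}[t]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Work & Channels & Resilience & Pr[termination] & Expected time\\
\midrule
\cite{Bra87} & classical, full information & $t<n/3$ & $1$ & $2^{O(n)}$\\
\cite{Fel88} & classical, private & $t<n/4$ & $1$ & $O(1)$\\
\cite{CR93} & classical, private & $t<n/3$ & $<1$ & $O(1)$ given termination\\
\cite{ADH08} & classical, private & $t<n/3$ & $1$ & $O(n^2)$\\
\cite{Wan15,BCP20} & classical, private & $t\le n/(3+\varepsilon)$ & $1$ & $O(1/\varepsilon)$\\
\cite{Wan15,BCP20} & classical, private & $t<n/3$ & $1$ & $O(n)$\\
\cite{BH05} & quantum, full information & $t<n/4$ & $1$ & $O(1)$\\
\cite{LSZ24} & quantum, full information & $t<n/3$ & $1$ & $O(n)$\\
\midrule
Theorem~\ref{thm:main} & classical, private & $t<n/3$ & $1$ & $O(1)$\\
Corollary~\ref{cor:quantum} & quantum, full information & $t<n/3$ & $1$ & $O(1)$\\
\bottomrule
\end{tabular}
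\caption{Asynchronous agreement against an unbounded adversary, without setup.}\label{tab}
\end{table}

\subsection{Relation to earlier constructions}

Several components are known. Lottery tickets that are sums of shared secrets come from~\cite{FM97,CR93}. We authenticate shares by the information checking of Rabin and Ben-Or~\cite{RB89}, applied to bivariate polynomials as in~\cite{CDD99}. The vote follows~\cite{Bra87,CR93}, and we use the binding property emphasized in~\cite{ABY22}. Fixing the eligible tickets before any is opened resembles the cover property of~\cite{DDL24}. Waiting for $n-t$ identical sets is the stable-vector technique of~\cite{ABD90}. Excluding suspects and lowering the sharing degree recalls player elimination~\cite{HMP00}.

The closest work is on \emph{shunning}~\cite{ADH08,Wan15,BCP20}, from which we take the rule that a process must discharge its earlier duties before it may serve again. There, each spoiled coin lets some correct processes identify some corrupted ones with certainty. At $n=3t+1$ the analyses exclude only $\Omega(n)$ of the $\Theta(n^2)$ pairs per spoiled coin, which gives linear time. We use accusations that are only probably true, of which one attack produces $\Omega(n^2)$. The new steps are decoding these accusations into a short list of guesses, tossing coins under a guess that may be wrong, and making all processes try a nearly exact guess together.

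\subsection{Related work}

\paragraph{The secret-sharing barrier.}
For $n\le4t$, every asynchronous verifiable secret sharing scheme fails to terminate with positive probability, even if constant error is allowed~\cite{BKR94,ADS20}. Our result is consistent with this, because some of our sharings may never open.

\paragraph{Other relaxations.}
Constant expected time and termination with probability~$1$ are known at optimal resilience if the first round is synchronous~\cite{Cho20}. Abraham, Asharov, Patra and Stern~\cite{AAPS23} agree on a core set in constant expected time, with perfect security for $t<n/4$ and statistical security for $t<n/3$. Mizrahi and Wattenhofer~\cite{MW26} toss perfectly secure coins with subcubic communication for $t\le(1/4-\varepsilon)n$.

\paragraph{Organization.}
Section~\ref{sec:overview} outlines the ideas. Section~\ref{sec:spec} states what we need from the coins, Section~\ref{sec:agree} derives agreement from it, and Section~\ref{sec:impl} builds the coins. Section~\ref{sec:cost} counts the costs and completes the proofs.

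\section{Overview of the construction}\label{sec:overview}

\subsection{Separating termination from luck}

Suppose a process receives shares that fail authentication. Their senders are almost certainly corrupted, so it is tempting to wait for other shares. But a lucky adversary can make honest shares fail, and then no others will come.

In our protocol, the correct processes can meet every waiting condition on their own, whatever the random choices are. An \emph{epoch}, which contains a constant number of coin tosses, therefore takes constant time in every execution. Chance affects only whether one of its coins is useful.

\subsection{Turning closed secrets into guesses}

A coin toss is a \emph{lottery} with a constant number $m$ of stages. In each stage, holders reveal their shares and verifiers publish verdicts on them. A holder may use a verifier only after that verifier has ruled on all of the holder's earlier reveals. Each holder--verifier pair can thus be late only once, and some stage has at most $n^2/m$ late pairs. If a secret of that stage is still closed, the main cause must be negative verdicts.

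\paragraph{Lemmas~\ref{lem:blocked} and~\ref{lem:list} (informal).}
If every stage has a closed secret, then about $t$ holders were each rejected by about $t$ verifiers. These conflicts yield at most $21$ sets of size $t$. Barring bad luck, one of them nearly equals $C$.

\subsection{Tossing coins under a guess}

Under a guess $L$, secrets are shared only outside $L$, with degree below $t/2$, and processes wait for only $t+1$ participants. At least $t+1$ correct processes lie outside any $t$-set, so the sharing always finishes. If $L$ is nearly $C$, the low degree still hides the secret. Moreover, too few corrupted processes remain to cause the conflicts needed to keep it closed.

Different processes hold different lists, and none knows which entry is good. So they run a lottery under all their guesses, and each nominates one winning guess near each of its own. Near $C$ the lottery works and has at most $m$ winners. Discarding rarely nominated guesses leaves a constant number in total, including a good one. The processes then try each of a constant number of rules for choosing among these.

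\section{Protocol specification and randomness requirements}\label{sec:spec}

We fix the constants
\[
k=21,\qquad m=63^2,\qquad w=3km,
\]
and put $g=\lfloor t/21\rfloor$ and $N=2^{\lceil\log_2n\rceil}$. Since $21(g+1)\ge t+1$, we have $n^2/m<(g+1)^2$.

\subsection{Communication rules}

Every message carries a label that identifies its epoch and its place in the protocol. Each label has a fixed format, and only the first well-formed message per sender and label is processed. A process buffers the messages of an epoch until it enters that epoch. All messages are treated as public, except those explicitly called private.

We use error-free reliable broadcast~\cite{ADD22,Che24}. This is a deterministic polynomial-time protocol for $t<n/3$ that sends an $\ell$-bit value with $O(n^2)$ messages and $O(n\ell+n^2\log n)$ bits. In every execution, correct processes never output different values. They all output the value of a correct sender within $O(1)$ time. If one correct process outputs a value, all do within $O(1)$ time. (Bracha's protocol~\cite{Bra87} gives the same guarantees with more bits.)

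To \emph{post} a value is to broadcast it reliably. A process that outputs a broadcast value notifies everyone. It \emph{accepts} the post once it has the value, has $n-t$ such notifications, and the post is \emph{valid}. The \emph{view} of a process is the set of posts it has accepted. Validity is a condition on the view that stays true as the view grows. A post that names other posts is valid once those are accepted and justify it as the protocol prescribes. An honest process issues only posts that are valid in its own view. Posts have two properties, with $\delta$ an absolute constant.
\begin{enumerate}[label=(P\arabic*)]
\item For each sender and label, all processes that accept a post while honest accept the same content. If the sender is honest at that moment, it issued this content.
\item Suppose that all correct processes have entered an epoch by time $T$, and that none halts. Every post of the epoch that a correct process has issued or accepted by $T$ is accepted by all correct processes by $T+\delta$.
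\end{enumerate}
For (P1), apply the broadcast guarantees to the execution up to the moment $T$ of acceptance, with faulty set $C_T$. The notifications show that some correct process has already output the same value. For (P2), note that the posts that made the given post valid are delivered as well. Time bounds below assume that no correct process has halted; Lemma~\ref{lem:progress} deals with halting.

\subsection{Shortlists}

In the procedure \Short{}, each process posts a list of at most $k$ items from an ordered domain. An item is \emph{popular} in a view if at least $(t+1)/m$ lists in the view contain it. By (P1), at most $knm/(t+1)\le w$ items are ever popular. After accepting $n-t$ lists, a process posts its set of popular items. It posts the set again whenever it grows, even after returning. It returns a set $S$ as soon as its view shows that $n-t$ processes have each posted exactly $S$.

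A \emph{selector} $\pi$ assigns an index $\pi(s)\in[s]$ to each $s\in[w]$, so there are $w!$ selectors. Let $S[\pi]$ be the $\pi(|S|)$-th smallest item of $S$, or a fixed default item if $S$ is empty.

\begin{lemma}[Shortlists]\label{lem:short}
All correct processes return from \Short{} within $O(1)$ time after they have all started it. Suppose a set $\Gamma$ of at most $m$ items meets the list of every correct process. Then for some selector $\pi$, all sets $S$ returned by correct processes have the same item $S[\pi]$, and this item lies in $\Gamma$.
\end{lemma}

\begin{proof}
Within time $\delta$, every correct process has accepted $n-t$ lists. The union of the popular sets in correct views grows at most $w$ times. So it is constant during one of the next $w+1$ intervals of length $\delta$. By (P2), at the end of this interval every correct process has exactly this union as its popular set, and has posted it. All return within a further $\delta$.

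Among any $n-t$ lists, $t+1$ come from correct processes, so every set posted by a correct process meets $\Gamma$. Any two returned sets were both posted by one correct process, since two sets of $n-t$ processes share $t+1$ members. Hence the returned sets form a chain. Choose an item of $\Gamma$ in the smallest one. It lies in all of them, and sets of equal size in a chain are equal. So some selector picks it from each.
\end{proof}

\subsection{Randomness requirements}

Each epoch $e=1,2,\dots$ consists of $w!+1$ \emph{calls}, which every process makes in order. A call returns a \emph{prize} in $[N]$. Between calls, processes may run other protocols that use only public information, their inputs and fresh randomness. The \emph{history} at a moment is everything the adversary has seen by then.

For the analysis, each call is given a \emph{target}. This may be any subset of $[N]$ of size at least $N/6$ that is determined by the history when the first honest process starts the call.

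\begin{proposition}[Coin interface]\label{prop:coin}
The calls can be implemented so that, for every adversary and every rule for targets, there is a random epoch number $e^*$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item In every execution, all correct processes return from a call within $O(1)$ time after they have all started it.
\item For some call of epoch $e^*$, the prizes returned by correct processes take at most $m$ values, and all lie in the target of that call.
\item $\Pr[e^*>j]\le c_0\,2^{-j/c_0}$ for all $j$, where $c_0$ is an absolute constant.
\item In every execution, the calls of epoch $e$ cost $O(n^5)$ messages, $O(e\,n^5\log n)$ bits, and local computation polynomial in $n$ and $e$.
\end{enumerate}
\end{proposition}

Property (b) is vacuous for a call from which no correct process returns.

\section{Agreement from the coin interface}\label{sec:agree}

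\subsection{Voting}

A process enters a \emph{vote} with a bit, its \emph{estimate}, and takes four steps.
\begin{enumerate}[label=V\arabic*.]
\item Post the estimate.
\item On accepting $n-t$ posts of step V1, post their majority bit, naming them.
\item On accepting $n-t$ posts of step V2, post $x$ if they all equal $x$ and post $\bot$ otherwise, naming them.
\item Wait for $n-t$ posts of step V3. If one of them is a bit $x$, the process is \emph{forced} to $x$. If all equal $x$, it also \emph{commits} to $x$.
\end{enumerate}
By (P2), a vote takes $O(1)$ time.

\begin{lemma}[One vote]\label{lem:vote}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item When the first honest process performs V3, the history determines a bit $u$ such that no correct process is ever forced to $1-u$.
\item If a correct process commits to $x$, every correct process that finishes is forced to $x$.
\item If all correct estimates are $x$, every correct process that finishes commits to $x$.
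\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be the majority of the V2 posts used by that first process. At least $t+1$ V2 posts equal $u$, so no $n-t$ of them equal $1-u$. Hence no V3 post of $1-u$ is ever valid, which gives (a). Part (b) holds because any two sets of $n-t$ V3 posts intersect. In (c), any $2t+1$ V1 posts have majority $x$, so all valid V2 and V3 posts equal $x$.
\end{proof}

\subsection{Repetition and halting}

In protocol \ABA{}, the first estimate of a process is its input. Before each call, the process takes part in a vote. After the call, its new estimate is its forced bit if it has one, and the parity of its prize otherwise. Three rules govern halting.
\begin{itemize}
\item A process sends $\done(x)$ to everyone, once, when it commits to $x$ or has received $\done(x)$ from $t+1$ processes.
\item After receiving $\done(x)$ from $n-t$ processes, it decides $x$ and halts.
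\item A process that has committed in epoch $e$ does not enter epoch $e+2$. It keeps serving the earlier epochs until it halts.
\end{itemize}
The target of a call is the set of prizes of parity $u$, where $u$ is given by Lemma~\ref{lem:vote}(a) for the preceding vote.

\begin{lemma}[Safety and progress]\label{lem:progress}
\ABA{} satisfies agreement and validity whatever the prizes are. All correct processes halt by time $O(e^*)$, and no honest process enters epoch $e^*+4$.
\end{lemma}

\begin{proof}
Consider the earliest vote in which a correct process commits, say to $x$. By Lemma~\ref{lem:vote}(b,c), every correct process that finishes a later vote commits to $x$ there. The first correct process to send $\done(y)$ has committed to $y$. So only $x$ can be decided. If all correct inputs are equal, Lemma~\ref{lem:vote}(c) for the first vote shows that $x$ is this input.

Let $e_0$ be the earliest epoch in which a correct process commits, or $\infty$ if there is none, and let $e_1=\min\{e_0,e^*\}+1$. After the call of Proposition~\ref{prop:coin}(b), all correct estimates equal the bit $u$ of that call. Thus, whichever term attains the minimum, every correct process that finishes the first vote of epoch $e_1$ commits in it. Hence no correct process enters epoch $e_1+2$. Finishing an epoch requires posts of correct processes, so no honest process enters epoch $e_1+3\le e^*+4$.

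No correct process refuses to enter an epoch up to $e_1$. While no correct process has halted, each of these epochs takes $O(1)$ time. So by time $O(e_1)$, either all correct processes have sent $\done(x)$ or one of them has halted. In both cases $t+1$ correct processes have sent $\done(x)$, and all halt within two more time units.
\end{proof}

\section{Implementing the interface with lotteries}\label{sec:impl}

Fix an epoch $e$. A \emph{block} consists of a \emph{rank} of $2\lceil\log_2(kn)\rceil+e$ bits and a prize of $\log_2N$ bits. Let $\kappa$ be the length of $kn$ blocks, so that $21n+e\le\kappa=O(e\,n\log n)$. We work in $\F=\F_{2^\kappa}$ and view an element as $kn$ blocks indexed by $[n]\times[k]$. Addition acts on each block separately. Processes are identified with distinct nonzero elements of $\F$.

\subsection{Guesses}

A \emph{guess} is either the empty set or a set of $t$ processes. A guess $L$ has participants $U=P\setminus L$, a quorum size $q$ and a degree $\theta$:
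\[
(q,\theta)=(2t+1,\;t)\quad\text{if }L=\emptyset,\qquad\qquad (q,\theta)=(t+1,\;10g)\quad\text{if }|L|=t .
\]
The set $U$ always contains at least $q$ correct processes. Moreover,
\begin{equation}\label{eq:slack}
q\ge2\theta+1\quad\text{for every guess},\qquad\qquad q\ge2\theta+g+1\quad\text{if }L\ne\emptyset .
\end{equation}
Guesses $L,L'$ are \emph{close} if $|L|=|L'|$ and $|L\setminus L'|\le4g$. The next two notions are used only in the analysis. A guess is \emph{right} at moment $T$ if it is empty or $|L\cap C_T|\ge t-2g$. It is \emph{sound} at $T$ if $|C_T\cap U|\le\theta$. A right guess stays right.

\begin{lemma}[Nearby guesses]\label{lem:near}
Right guesses of the same size are close. If $L$ is ever right, $L'$ is close to $L$, and $L''$ is close to $L'$, then $L''$ is sound at all times.
\end{lemma}

\begin{proof}
Both claims are clear for empty guesses. Two nonempty right guesses share at least $2(t-2g)-|C|\ge t-4g$ members of $C$. A nonempty right guess has $|C\setminus L|\le2g$, so $|C\setminus L''|\le2g+4g+4g=\theta$.
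\end{proof}

\subsection{Sharing and opening}

A lottery has $m$ stages. A \emph{sharing} belongs to one stage and has a dealer and a guess, which fixes $U$, $q$ and $\theta$. We call a sharing sound if its guess is sound. All polynomials sent in it have degree at most $\theta$ in each variable. Each member of $U$ acts in three roles: signer $a$, holder $p$ and verifier $v$.

\begin{enumerate}[label=S\arabic*.]
\item \emph{Deal.} The dealer picks uniform polynomials $F(X,Y)$ and $G_b(Y)$ for $b\in U$. In one private message, it sends each $a\in U$ a column $c_a=F(\cdot,a)$, a row $f_a=F(a,\cdot)$, and masks $\gamma_{b,a}=G_b(a)$ for $b\in U$.

\item \emph{Test.} After receiving this message, $b\in U$ posts a uniform challenge $\lambda_b\in\F$. The dealer answers each challenge it accepts, and numbers its answers $1,2,\dots$. An answer is a post that names the challenge of some $b$ and contains
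\[
H_b(Y)=G_b(Y)+\lambda_bF(\lambda_b,Y).
\]
For each $i\le n$, a process $a\in U$ posts $\pass(i)$ once it has accepted the first $i$ answers, provided that one of them names its own challenge and that each satisfies $H_b(a)=\gamma_{b,a}+\lambda_bc_a(\lambda_b)$.

\item \emph{Sign.} This step is private and is run independently for every $(a,p,v)\in U^3$. Signer $a$ sets $x=c_a(p)$, picks uniform $x',\alpha,\beta,\beta'\in\F$, and computes tags $\sigma=\alpha x+\beta$ and $\sigma'=\alpha x'+\beta'$. It sends $(x,x',\sigma,\sigma')$ to $p$, and the key $(\alpha,\beta,\beta')$ to $v$. Verifier $v$ tells $p$ when it has the key. When $p$ has both messages and $x=f_p(a)$, it picks a uniform $\mu\in\F$ and sends $v$ the triple
\[
(\mu,y,z)=(\mu,\;x'+\mu x,\;\sigma'+\mu\sigma).
\]
If $z=\alpha y+\beta'+\mu\beta$, then $v$ sends $p$ its approval.

\item \emph{Choose verifiers.} For each $a$, holder $p$ posts a set $W_{a,p}\subseteq U$ of $q$ verifiers that have approved, as soon as it has a valid one. The post is valid once, for every $v\in W_{a,p}$, the pair $(p,v)$ is \emph{cleared} in all earlier stages of the lottery, as defined below.

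\item \emph{Certify.} As soon as it can, the dealer posts a \emph{certificate}. This consists of an index $i$, a set $R\subseteq U$ of $q$ holders, and a set $V_p\subseteq U$ of $q$ signers for each $p\in R$. It is valid once, for all $p\in R$ and $a\in V_p$, the view contains $W_{a,p}$ and the post $\pass(i)$ of $a$. The sharing is \emph{complete} in a view that contains its certificate.
\end{enumerate}
The dealer can find a certificate in polynomial time, by trying each $i$ and counting.

\paragraph{Opening.}
When $p$ ends a stage, it posts one \emph{reveal} with its rows of all sharings of that stage, using zero for missing rows. It also sends each $v$ one private message, possibly empty, with the tags $\sigma$ it holds for $v$. Once $v$ has ended the stage and has both, it posts one \emph{verdict}, which names the reveal. For each sharing and signer $a$, the verdict is \emph{positive} if $v$ has a key and a tag with $\sigma=\alpha f_p(a)+\beta$, where $f_p$ is the revealed row. Otherwise it is \emph{negative}. Processes keep posting verdicts until they halt. The following notions refer to a view.
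\begin{itemize}
\item The pair $(p,v)$ is \emph{cleared} in a stage if the view contains that stage's verdict of $v$ on $p$.
\item The pair $(p,v)$ is a \emph{conflict} if, for some sharing and signer $a$, we have $v\in W_{a,p}$ and the corresponding verdict is negative.
\item In a complete sharing, the row of $p\in R$ is \emph{confirmed} if, for every $a\in V_p$, more than $\theta$ members of $W_{a,p}$ gave positive verdicts.
\item A complete sharing is \emph{open} if $\theta+1$ rows are confirmed, and \emph{closed} otherwise. Its \emph{opened value} is obtained by interpolating the points $(p,f_p(0))$ of $\theta+1$ confirmed rows and evaluating at $0$.
\end{itemize}

A \emph{mishap} is any of the following events, in any sharing of the epoch.
\begin{enumerate}[label=(M\arabic*)]
\item At some moment, for some $i$, the honest processes that have posted $\pass(i)$ hold columns that do not come from one polynomial of degree at most $\theta$ in each variable.
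\item At some moment, two honest processes $p,v$ have issued posts that form a conflict.
\item While $a$ and $v$ are honest, $v$ gives a positive verdict for signer $a$ on a row with $f_p(a)\ne c_a(p)$.
\end{enumerate}

\begin{lemma}[Mishaps are rare]\label{lem:mishap}
Epoch $e$ has a mishap with probability $O(2^{-e})$.
\end{lemma}

\begin{proof}
Fix a sharing.

\emph{(M1).} Let $A$ be the set of processes in question, and let $b\in A$ be the last to draw its challenge. The columns and masks of $A$ are fixed before $\lambda_b$ is drawn. All members of $A$ checked the same answer to $b$. So the vector $(\gamma_{b,a}+\lambda_bc_a(\lambda_b))_{a\in A}$ lies in the Reed--Solomon code of degree $\theta$ on $A$. The columns are inconsistent, so for some $s$ the vector of their $X^s$-coefficients lies outside this code. Apply a linear functional that vanishes on the code but not on that vector. It shows that $\lambda_b$ is a root of a fixed nonzero polynomial of degree at most $\theta+1\le n$. A union bound over $b$ and $A$ gives probability at most $n^22^n2^{-\kappa}$.

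\emph{(M2).} Here $v$ approved, although $\sigma\ne\alpha x+\beta$. Both the data of $p$ and the key of $v$ were fixed before $\mu$ was drawn, and only one value of $\mu$ passes the test. The probability is at most $2^{-\kappa}$ per triple.

\emph{(M3).} Given $x$, the values $x',\sigma,\sigma',\alpha$ are independent and uniform. The key is used in just two tests. If $\tilde\sigma$ denotes the tag presented at the opening, they can be written as
\[
z-\sigma'-\mu\sigma=\alpha\,(y-x'-\mu x),\qquad\qquad \tilde\sigma-\sigma=\alpha\,(f_p(a)-x).
\]
Consider a modified execution in which $v$ rejects whenever the coefficient of $\alpha$ is nonzero. There (M3) cannot occur for this triple. Until $a$ or $v$ is corrupted, the modified execution is independent of $\alpha$. Up to then it coincides with the real one, unless $\alpha$ is one of two values that it determines. The probability is at most $2\cdot2^{-\kappa}$ per triple.

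An epoch has $O(1)$ stages, each with at most $kn$ sharings (Sections~\ref{sec:lottery} and~\ref{sec:calls}). The total is $O(n(n^22^n+3n^3)2^{-\kappa})=O(2^{-e})$.
\end{proof}

\subsection{Lotteries}\label{sec:lottery}

A lottery is \emph{blind}, in which case only the empty guess is allowed, or \emph{guided}, in which case only $t$-sets are allowed. A process $j$ enters by posting a list of at most $k$ distinct guesses. It then goes through the $m$ stages in order. Within a stage it applies the following rules concurrently.
\begin{enumerate}[label=L\arabic*.]
\item Deal one sharing for each guess in the list. Take part in the stage's sharings for all accepted lists.
\item Wait for $n-t$ dealers whose lists are accepted and whose sharings in this stage are all complete. Then post an \emph{entry}, formed as follows. Let $L$ be the $i$-th guess of $j$. If $t+1$ distinct dealers have a complete sharing with a guess close to $L$, the entry contains a \emph{ticket} $(j,i)$. This ticket has guess $L$ and names one such sharing from each of $t+1$ dealers.
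\item Post an endorsement of each accepted entry, until $n-t$ entries have $n-t$ endorsements each. Then stop endorsing, and post a \emph{slate} that names $n-t$ such entries.
\item On accepting $n-t$ slates, post a \emph{relay} that names them.
\item On accepting $n-t$ relays, end the stage: stop applying L1--L4, and post the reveal.
\end{enumerate}
A \emph{draw} is a set of $n-t$ relays of one stage. Its tickets are those reached through its relays, their slates and their entries. A ticket $(j,i)$ is open if all its sharings are open. Its rank and prize are then given by block $(j,i)$ of the sum of their opened values.

For a draw $D$ and a guess $L$, let $D_L$ be the set of tickets of $D$ whose guess is close to $L$. If $D_L$ is nonempty and all its tickets are open, its \emph{winner} is its ticket of smallest rank, with ties broken by index.

After ending stage $m$, a process inspects its view without waiting. For each of its guesses $L$, it goes through the $m$ draws $D$ it used in L5. It outputs the first winner of a set $D_L$ that is defined, if there is one.

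\begin{lemma}[Lotteries always finish]\label{lem:live}
For all lists and all random choices, all correct processes finish a lottery within $O(1)$ time after they have all entered it.
\end{lemma}

\begin{proof}
Suppose all correct processes have begun a stage. Once one of them ends it, all do within $\delta$, by (P2). Until then they all apply L1--L4, and each of the following steps takes $O(1)$ time.

All correct processes have ended the earlier stages, so all pairs of correct processes become cleared in those stages. Consider a sharing with a correct dealer. Let $i$ be the number of its last answer to a correct process. All correct members of $U$ post $\pass(i)$, and S3 ends in approval for all triples of correct members. There are at least $q$ correct members, so $W_{a,p}$ is posted for all correct $a,p\in U$. Hence the dealer posts a certificate.

There are at least $n-t$ correct dealers, so every correct process posts an entry. Unless a correct process has already posted a slate, each of these entries receives $n-t$ endorsements. Either way some correct process posts a slate, and then all do, by (P2). Finally all post relays and end the stage.
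\end{proof}

\subsection{Closed sharings and evidence}

The next lemma is purely combinatorial. It holds even after a mishap.

\begin{lemma}[Blocking causes conflicts]\label{lem:blocked}
Suppose that in each of the $m$ stages we are given a sharing that is closed in a fixed view of a correct process. Then for one of these sharings, at least $q-\theta-g$ processes $p\in U$ each form conflicts $(p,v)$ with at least $q-\theta-g$ processes $v\in U$.
\end{lemma}

\begin{proof}
In the sharing given for stage $r$, at least $q-\theta$ holders $p\in R$ have unconfirmed rows. For each of them, choose $a\in V_p$ with at most $\theta$ positive verdicts from $W_{a,p}$. Then at least $q-\theta$ verifiers $v\in W_{a,p}$ have a verdict that is negative or absent from the view. A negative verdict makes $(p,v)$ a conflict. If the verdict is absent, call the pair \emph{late in stage $r$}.

A pair that is late in stage $r$ is not cleared in stage $r$. It is cleared in all earlier stages, because $W_{a,p}$ is valid. So each pair is late in at most one stage, and some stage has at most $n^2/m<(g+1)^2$ late pairs. In that stage, at most $g$ holders have more than $g$ late verifiers. The other unconfirmed holders are as claimed.
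\end{proof}

\emph{Evidence} consists of a set $A$ of $t-g$ processes and, for each $p\in A$, a set $B_p$ of $t-g$ processes $v$ such that $(p,v)$ is a conflict.

\begin{corollary}[A winner or evidence]\label{cor:either}
If all correct processes enter a blind lottery with the list $(\emptyset)$, then each that finishes has a winner or has evidence in its view.
\end{corollary}

\begin{proof}
Each entry of a correct process contains a ticket, so every draw has tickets. If there is no winner, every stage has a closed sharing. Apply Lemma~\ref{lem:blocked} with $q-\theta-g=t+1-g$.
\end{proof}

\begin{lemma}[Decoding evidence]\label{lem:list}
From evidence in its view at moment $T$, a correct process can compute in polynomial time a list of at most $k$ nonempty guesses. If the epoch has no mishap, one of them is right at $T$.
\end{lemma}

\begin{proof}
Call $p,p'\in A$ \emph{alike} if $|B_p\cap B_{p'}|\ge t-2g$; in particular, $p$ and $p$ are alike. Start the list with the set $A$. While some remaining $p\in A$ is alike to at least $g+1$ remaining members, add $B_p$ to the list and delete those members. Since $t<21(g+1)$, there are at most $20$ such steps. Pad each listed set to size $t$, and drop duplicates.

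Suppose there is no mishap. If at most $g$ members of $A$ are honest at $T$, then $|A\cap C_T|\ge t-2g$ and the first guess is right. Otherwise $A$ has at least $g+1$ honest members. Each honest member $p'$ has $B_{p'}\subseteq C_T$, since (M2) does not occur. As $|C_T|\le t$, any two honest members are alike. So the loop cannot stop before it deletes some honest $p'$. The set $B_p$ added in that step satisfies $|B_p\cap C_T|\ge|B_p\cap B_{p'}|\ge t-2g$.
\end{proof}

\subsection{Fairness under a right guess}

Fix a stage, and suppose its lottery has a target that is determined before any honest process ends a stage of it. Let $\tau$ be the first moment at which an honest process is about to end our stage, and let $\tau=\infty$ if there is none. Up to $\tau$, no honest process has posted a reveal for the stage. The following definitions assume $\tau<\infty$.

The $2t+1$ relays used by this first process name $2t+1$ slates each. Since $(2t+1)^2>tn$, some slate is named by at least $t+1$ of them. Call the first such slate the \emph{core}. We define two sets of tickets of the stage.
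\begin{itemize}
\item $\cK$ consists of the tickets in the entries of the core whose guess is right at $\tau$.
\item $\cT$ consists of the tickets that lie, at $\tau$, in the view of an honest process, and whose sharings are all sound at $\tau$.
\end{itemize}
The history at $\tau$ determines both sets. We have $|\cT|\le kn$, and $\cK\subseteq\cT$ by Lemma~\ref{lem:near}.

Consider a sharing named by a ticket of $\cT$. By~\eqref{eq:slack}, its certificate has at least $\theta+1$ signers that are honest at $\tau$. Let $F^*$ be the polynomial determined by the columns of the first $\theta+1$ of them. The \emph{latent value} of the sharing is $F^*(0,0)$. Summing latent values gives each ticket of $\cT$ a latent rank and a latent prize.

The stage is \emph{lucky} if $\tau=\infty$, or $|\cK|\le t$, or the following holds: a unique ticket of $\cT$ has the smallest latent rank, it lies in $\cK$, and its latent prize lies in the target. In the last case we call this ticket the \emph{champion}.

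\begin{lemma}[Luck]\label{lem:luck}
Conditional on which earlier stages, in this and all preceding lotteries, are lucky, a stage is lucky with probability at least $1/(36k)$.
\end{lemma}

\begin{proof}
Regard all random choices as drawn in advance. Condition on the adversary's coins, on all choices made outside the stage, and on a history at $\tau<\infty$. This determines which earlier stages are lucky, because their moments $\tau$ come no later. The choices of the stage are now uniform among those that produce the history.

Consider a sharing that is sound at $\tau$ and whose dealer is honest at $\tau$. The polynomial $Z(X)=\prod_{j\in C_\tau\cap U}(1-X/j)$ has degree at most $\theta$, and $Z(0)=1$. For $\Delta\in\F$, change the choices in this sharing by
\begin{align*}
F(X,Y)&\mapsto F(X,Y)+\Delta Z(X)Z(Y),\\
G_b(Y)&\mapsto G_b(Y)-\Delta\lambda_bZ(\lambda_b)Z(Y)&&\text{for each answered challenge},\\
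x'&\mapsto x'-\mu\Delta Z(p)Z(a)&&\text{for each }(a,p,v)\text{ with }a,p\notin C_\tau .
\end{align*}
The choices of processes in $C_\tau$ are untouched. So are their rows, columns and masks, because $Z$ vanishes on them. Every answer $H_b$ and every key is unchanged. If $a$ or $p$ lies in $C_\tau$, then $F(p,a)$ is unchanged, and so is the whole exchange in S3. If neither does, then $y=x'+\mu x$ is unchanged, and hence so is $z=\alpha y+\beta'+\mu\beta$. Every comparison made by an honest process has the same outcome as before. By induction on the steps of the execution, the history up to $\tau$ is the same.

The change is thus a bijection on the choices that produce the history. It adds $\Delta$ to $F(0,0)$ and affects no other sharing. Hence the values $F(0,0)$ of all such sharings are independent and uniform.

If a dealer is honest at $\tau$, then $F^*=F$. If it is corrupted, the history contains the columns it delivered, and so determines $F^*$. Each ticket of $\cT$ names a sharing of an honest dealer, and different tickets use different blocks. So the latent ranks and prizes of $\cT$ are independent and uniform.

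Suppose $|\cK|\ge t+1$. The ranks are distinct with probability at least $1/2$. Given that, the smallest belongs to $\cK$ with probability $|\cK|/|\cT|\ge1/(3k)$. Its prize lies in the target with probability at least $1/6$.
\end{proof}

An epoch is \emph{good} if it has no mishap and all its stages are lucky.

\begin{lemma}[Lotteries with right guesses]\label{lem:fair}
Consider a lottery in a good epoch. Suppose that every correct process that enters it has a guess that is right on entry, and that some correct process finishes it. Then every stage has a champion. Moreover, the following holds for every correct process that has finished, and every right guess $L$ allowed in the lottery.
\begin{enumerate}[label=(\alph*)]
\item If $D$ is a draw in its view and the winner of $D_L$ is defined, then this winner is the champion of the stage of $D$, and its prize is the latent prize.
\item If the lottery is guided and $L$ is in its list, it outputs a winner for $L$.
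\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Champions exist.} The core names at least $t+1$ entries of correct processes. Each of these processes waited for $n-t$ dealers, of which $t+1$ are correct and have a right guess. Right guesses are close, so its entry has a ticket with a right guess. Hence $|\cK|\ge t+1$, and the lucky stage has a champion.

\emph{We have $\cK\subseteq D_L\subseteq\cT$.} The draw $D$ contains one of the $t+1$ relays that name the core, and the guesses of $\cK$ are close to $L$. This gives the first inclusion. For the second, the sharings of a ticket in $D_L$ are always sound, by Lemma~\ref{lem:near}. The entry of this ticket has $n-t$ endorsements, and $n-t$ processes had posted slates by $\tau$. Some correct process belongs to both groups. It accepted the entry before posting its slate, hence before $\tau$.

\emph{Opened values are latent values.} Take a sharing of a ticket in $D_L$. Since (M1) does not occur, every correct signer $a$ in its certificate has $c_a=F^*(\cdot,a)$. Let $f_p$ be a confirmed row. By soundness, each correct $a\in V_p$ has a positive verdict from a correct verifier. Since (M3) does not occur, $f_p(a)=F^*(p,a)$. There are at least $q-\theta\ge\theta+1$ such signers, so $f_p=F^*(p,\cdot)$. The opened value is therefore $F^*(0,0)$. Together with the two inclusions, this proves (a).

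\emph{Some stage opens.} The sets $D_L$ are nonempty. If there is no output for $L$, each stage has a closed sharing that is always sound. In a guided lottery, \eqref{eq:slack} gives $q-\theta-g>\theta$. So Lemma~\ref{lem:blocked} yields a correct holder in conflict with a correct verifier. This is the mishap (M2), which proves (b).
\end{proof}

\subsection{The calls of one epoch}\label{sec:calls}

The \emph{first call} of an epoch has four steps.
\begin{enumerate}[label=E\arabic*.]
\item Run a blind lottery with the list $(\emptyset)$. Then post one \emph{flag}, as Corollary~\ref{cor:either} allows. A \emph{prize flag} names a draw $D$, and is valid once the winner of $D_\emptyset$ is defined. An \emph{evidence flag} contains evidence, and is valid once its conflicts are in the view. Wait for $n-t$ flags.
\item If one of these is an evidence flag, compute a list from it by Lemma~\ref{lem:list}. Otherwise take the list with no guesses. Run a guided lottery with this list.
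\item Run \Short{} on the guesses of the winners output in E2. Let $S$ be the result.
\item If one of the flags from E1 is a prize flag, return the prize of its winner. Otherwise return $1$.
\end{enumerate}
There is one \emph{further call} for each selector $\pi$. In it, the process runs a guided lottery with the single guess $S[\pi]$. It returns the prize of its winner, or $1$ if it has none.

In the analysis, the lottery of E2 has target $[N]$. Every other lottery has the target of its call.

\begin{proof}[Proof of Proposition~\ref{prop:coin}(a)--(c)]
Part (a) follows from Lemmas~\ref{lem:short} and~\ref{lem:live}, Corollary~\ref{cor:either} and (P2).

Let $e^*$ be the first good epoch. For (b), we may assume that some correct process returns from every call of this epoch. Suppose first that every correct process that completes E1 has a prize flag among its $n-t$ flags. By Lemma~\ref{lem:fair}(a), the first call then returns only prizes of the $m$ champions of the blind lottery. These lie in the target.

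Otherwise some correct process has $n-t$ evidence flags. Any two sets of $n-t$ flags intersect, so every correct process that completes E1 has an evidence flag. By Lemma~\ref{lem:list}, each enters the lottery of E2 with a right guess. By Lemma~\ref{lem:fair}, each that finishes outputs a champion. The guesses of the champions are right, and form a set $\Gamma$ of size at most $m$. By Lemma~\ref{lem:short}, there is a selector $\pi$ such that $S[\pi]$ is the same right guess at all correct processes. By Lemma~\ref{lem:fair} again, the call for $\pi$ returns only prizes of its $m$ champions. This proves (b).

An epoch has $m(w!+2)$ stages. By Lemma~\ref{lem:luck}, they are all lucky with probability at least $p_0=(36k)^{-m(w!+2)}$, conditional on the luck of the earlier epochs. If $e^*>2j$, then either each of the epochs $j+1,\dots,2j$ has an unlucky stage, or one of them has a mishap. By Lemma~\ref{lem:mishap},
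\[
\Pr[e^*>2j]\le(1-p_0)^j+O(2^{-j}),
\]
which gives (c).
\end{proof}

\section{Complexity}\label{sec:cost}

\subsection{Cost accounting}

\begin{proof}[Proof of Proposition~\ref{prop:coin}(d)]
Labels and formats are fixed, so the following counts include sharings and posts started by corrupted processes.

A sharing has at most $n$ challenges and $n$ answers, of $O(n\kappa)$ bits each. It has $O(n^2)$ posts $\pass(i)$ and $W_{a,p}$, of $O(n)$ bits each, and a certificate of $O(n^2)$ bits. Its private messages contain $O(n^3)$ field elements. A stage has at most $kn$ sharings, $n$ reveals of $O(n^2\kappa)$ bits, and $n^2$ verdicts of $O(n^2)$ bits. All remaining posts of an epoch number $O(n^2)$ and have $O(n^2)$ bits each.

An epoch therefore has $O(n^3)$ posts, of total length $O(n^3\kappa)$. Broadcasting them takes $O(n^5)$ messages and, including labels, $O(n^4\kappa+n^5(\log n+e))$ bits. The private traffic adds $O(n^4)$ messages and $O(n^4\kappa)$ bits. Since $\kappa=O(e\,n\log n)$, the total is $O(e\,n^5\log n)$. Each local step consists of field arithmetic, interpolation, counting or a step of the broadcast protocol.
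\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:progress} gives agreement, validity, and halting by time $O(e^*)$. Proposition~\ref{prop:coin}(c) gives the tail bound. The votes add $O(n)$ short posts per epoch. So the protocol sends $O(e^*n^5)$ messages and $O((e^*)^2n^5\log n)$ bits, and its computation is polynomial in $n$ and $e^*$. Every fixed moment of $e^*$ is $O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
Li, Sun and Zhu~\cite[Theorem~1]{LSZ24} prove the following. Suppose a classical asynchronous agreement protocol is secure against an adaptive Byzantine adversary with private channels, and remains so when processes keep all their past states. Then there is a quantum protocol against the full-information adversary with the same resilience, expected time and expected number of messages. Our adversary learns the entire past of a corrupted process, so their theorem applies to \ABA{}.
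\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acs}]
We use the deterministic reduction of Most\'efaoui and Raynal~\cite{MR17}. For $t<n/3$, it solves multivalued agreement with one binary agreement, $O(n^2)$ further messages and $O(1)$ further time. The common output may be $\bot$, but it is $x$ if all correct inputs are $x$.

Each process posts its input. On accepting $n-t$ inputs, it posts a \emph{proposal} that names them. On accepting $n-t$ proposals, it posts a \emph{report} that names them. It then waits for $n-t$ reports. Consider the reports used by the first honest process to get this far. Let $K$ be the set of processes whose proposals are named in at least $t+1$ of them. Then
\[
|K|(2t+1)+(n-|K|)\,t\ge(2t+1)^2,
\]
so $|K|\ge t+1\ge N/6$. Any view with $n-t$ reports contains the proposals of all members of $K$. We give every call the target $K$.

The processes now make the calls in order. After each call they run \Short{} on their prizes, with result $S'$. Then, for each selector $\pi$ in turn, they run multivalued agreement on $S'[\pi]$, with result $j$, followed by binary agreement on whether a proposal of $j$ is in their view. At the first binary result $1$ they start nothing further. A correct process has then accepted the proposal of $j$, so all do by (P2). Each sends $\done$ with the inputs named by this proposal, and the first two halting rules of Section~\ref{sec:agree} complete the protocol. All correct processes see the same sequence of results, so the output is always correct.

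Consider the call of Proposition~\ref{prop:coin}(b), if it is reached. By Lemma~\ref{lem:short}, for some selector all correct processes enter the multivalued agreement with the same $j\in K$. They then all enter the binary agreement with $1$. So $O(e^*)$ calls and instances of \ABA{} are started. Each instance uses fresh randomness. Conditional on the execution until an honest process first starts it, its own first good epoch has the tail of Proposition~\ref{prop:coin}(c). It thus adds $O(1)$ expected time and $O(n^5\log n)$ expected bits. Summing over the instances started, and using $\E[(e^*)^2]=O(1)$, gives the stated bounds.
\end{proof}

\section{Conclusions and open problems}

Almost-sure termination does not increase the asymptotic expected time of asynchronous agreement, even at $n=3t+1$. Statistical checks are compatible with it, provided that the correct processes can always proceed after a check has misled them.

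Our time constant is dominated by the $w!$ selectors and by the demand that all stages of an epoch be lucky together. A protocol with a moderate constant would be valuable. The communication is also far above the quadratic lower bound, which holds even with quantum channels~\cite{Olk26}. Can an asynchronous protocol with $t<n/3$ terminate almost surely in constant expected time with nearly quadratic communication? How many qubits does its quantum counterpart need?

\end{document}
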